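\documentclass[twoside]{article}

\usepackage{a4wide, amsmath, amssymb, mathptmx, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Chern classes of vector bundles on finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
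\maketitle

\begin{abstract}
We show that arbitrary rational Chow classes $\gamma_1,\dots,\gamma_r$ on a smooth projective variety of characteristic zero become the Chern classes of a rank $r$ vector bundle on a smooth finite cover, however small $r$ is compared with the dimension. If the discriminant is positive, the bundle can be chosen slope stable. Hence, up to finite covers, a topological bundle is algebraic whenever its rational Chern classes are, and every positive discriminant on $\PP^n$ occurs for a stable bundle with arbitrary higher Chern classes. We also answer a question of Langer by exhibiting flat bundles that deform to the trivial flat bundle on no finite cover.
\end{abstract}

\section*{Introduction}

By a theorem of Deligne and Sullivan \cite{DS}, the topology of a flat complex vector bundle on a compact manifold can be made trivial by a finite covering. In \cite{La1} Langer began to look for algebraic counterparts of this fact, allowing the covering to ramify. He showed that pull-backs of a numerically flat bundle are filtered by line bundles whose normalized first Chern classes tend to zero. He also raised the question whether every flat bundle can be deformed to the trivial one on some finite cover, which would give a weak form of Bloch's conjecture. Behind this lies a general problem: how much of the difference between algebraic and topological vector bundles survives on finite covers? One half of the problem concerns existence of bundles, and the other concerns their deformations.

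Without covers, existence is understood in low dimension. A topological bundle with algebraic Chern classes is algebraic on a surface by Schwarzenberger \cite{Sch}, and on a threefold by Atiyah--Rees \cite{AR} (rank $2$ on $\PP^3$) and B\u anic\u a--Putinar \cite{BP}. Bundles whose rank is small compared with the dimension are expected to be very scarce: Hartshorne \cite{Ha} conjectured that rank $2$ bundles on $\PP^n$ split for $n\ge 7$. Motivic methods give both obstructions \cite{AFH} and existence theorems in all ranks \cite{ABH}, but on affine varieties, for example on the Jouanolou device of $\PP^n$. On finite covers, the rank one case is the covering trick of Bloch and Gieseker \cite{BG}.

The main purpose of this paper is to solve the existence problem on finite covers in every rank and dimension.

\medskip

Fix an algebraically closed field $k$ of characteristic zero and a smooth projective $k$-variety $X$ of dimension $d\ge 2$. We write $A^*(X)$ for the Chow ring of $X$ modulo rational equivalence, tensored with $\QQ$. A \emph{cover} of $X$ is a finite surjective morphism from a smooth projective variety. We call a class in $A^2(X)$ \emph{positive} if on some cover it is a non-empty sum of products of two ample $\QQ$-divisor classes.

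\begin{theorem}\label{main}
Let $r\ge 2$ and let $\gamma_i\in A^i(X)$, $i=1,\dots,r$, be arbitrary classes.
\begin{enumerate}
\item There exist a cover $f:Y\to X$ and a rank $r$ vector bundle $E$ on $Y$ with $c_i(E)=f^*\gamma_i$ in $A^i(Y)$ for $i=1,\dots,r$. One can take for $E$ a direct sum of line bundles.
\item If $\Delta(\gamma):=2r\gamma_2-(r-1)\gamma_1^2$ is positive and $H$ is an ample line bundle on $X$, then one can instead choose $f$ and $E$ so that $E$ is slope $f^*H$-stable.
\end{enumerate}
\end{theorem}

The first part says that every homogeneous monic polynomial over $A^*(X)$ splits into linear factors on a cover. For instance, every class of codimension $r$ becomes the $r$-th power of a divisor class. This may be compared with the theorem of Koll\'ar and Voisin \cite{KV}, which writes any cycle as a combination of flat push-forwards of products of divisors. The second part is an analogue, in all dimensions, of the existence of stable bundles with large $c_2$ on surfaces \cite{Ma1}. It places no condition on $\gamma_3,\dots,\gamma_r$.

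In particular, every $\PP^n$ has a cover carrying a stable rank $2$ bundle with $c_1=0$ and $c_2=h^2$, where $h$ is the hyperplane class. As far as we know, already this case is new for large $n$. More generally, Corollary \ref{projective-space} determines exactly which classes on $\PP^n$ are Chern classes of semistable bundles on covers. Thus no restriction on Chern classes that persists on finite covers can account for Hartshorne's conjecture. We also obtain the following comparison with topology.

\begin{theorem}\label{topological}
Let $k=\CC$ and let $V$ be a topological complex vector bundle of rank $r\ge 2$ on $X$. Then the following conditions are equivalent:
\begin{enumerate}
\item the classes $c_i(V)\in H^{2i}(X,\QQ)$ are algebraic,
\item there is a finite surjective morphism $f:Y\to X$ from a normal projective variety such that $f^*V$ admits an algebraic structure.
\end{enumerate}
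\end{theorem}

Deformations of flat bundles behave in the opposite way. In Theorem \ref{rigid} we give, in each dimension $d\ge 2$, a unitary flat bundle of rank $2$ that cannot be deformed to the trivial flat bundle on any finite cover. So the answer to Langer's question is negative. This is a short consequence of the theory of rank $2$ local systems due to Simpson and Corlette--Simpson \cite{CS}. We do not settle Bloch's conjecture.

\medskip

The proof of Theorem \ref{main} rests on two observations. First, on a cover every divisor class is a combination of fibres of morphisms to $\PP^1$. Maruyama's elementary transformations \cite{Ma2} along distinct fibres do not interact, so they change the Chern character linearly. Second, these changes can be given any value in degrees $3,\dots,r$. To see this we vary a flag of subbundles on covers, as in \cite{La1}, but one step at a time. Averaging over the resulting flags produces the divided difference operators of \cite{BGG} and \cite{De}, and quotients of rank $1$ and $2$ together yield both signs. A convexity argument then turns approximate solutions into exact ones. To obtain stability we use cyclic covers with many branch fibres, an idea borrowed from Faltings and W\"ustholz \cite{FW}.

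\medskip

Section 1 collects the covers that we need. In Section 2 we study averages of Chern characters of quotient bundles, and in Section 3 we use them to modify a bundle along one pencil. Theorem \ref{main} is proved in Section 4 and Theorem \ref{topological} in Section 5. Section 6 is devoted to flat bundles.

\subsection*{Notation}

Varieties are irreducible. Subbundles and quotient bundles are locally free with locally free complementary term, and $\PP(E)$ parametrizes rank one quotients of $E$. Stability always means slope stability. For a bundle of rank $r$ we set
$$\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2=c_1(E)^2-2r\ch_2(E).$$

Pull-back to a cover is injective on $A^*$, and we usually omit it from the notation. It preserves ampleness, global generation and semistability (see \cite[Lemma 3.2.2]{HL}). Two covers are not assumed to have a common smooth refinement: each new cover is constructed on top of the previous one.

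\section{Preliminaries}

\subsection{Roots and flags}

\begin{lemma}\label{standard}
\begin{enumerate}
\item Every class in $A^1(X)$ is the first Chern class of a line bundle on some cover.
\item Let $E$ be a vector bundle and let $Z\subsetneq\PP(E)$ be a closed subset. Then on some cover $Y$ the bundle $E$ has a quotient line bundle whose classifying map $Y\to\PP(E)$ does not factor through $Z$. In particular, $E$ has a full flag of subbundles on some cover.
\item Every class in $A^*(X)$ is a polynomial in divisor classes on some cover.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is \cite[Lemma 2.1]{BG}. For the second one, embed $\PP(E)$ in a projective space. Let $Y\subset\PP(E)$ be cut out by $r-1$ general hypersurfaces of degree $m\ge d$, where $r$ is the rank of $E$. By Bertini's theorem $Y$ is smooth, irreducible and not contained in $Z$. Containing a given variety of positive dimension imposes at least $m+1>d$ conditions on a hypersurface of degree $m$. So each successive hypersurface meets all the fibres over $X$ properly, and $Y\to X$ is finite and surjective. The last assertion follows from the second one, because $A^*(X)$ is spanned by Chern characters of vector bundles.
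\end{proof}

\subsection{Splitting of binary forms}

\begin{lemma}\label{binary}
Let $G$ be a rank $2$ bundle and let $L$ be a line bundle on $X$ such that $G\otimes L$ is globally generated. Then on some cover there exist line subbundles $S_1,\dots,S_d\subset G$ with
$$\frac1d\sum_{\nu=1}^d c_1(S_\nu)=-c_1(L).$$
\end{lemma}

\begin{proof}
The bundle $\Sym^dG\otimes L^d$ is globally generated of rank $d+1$, so its general section $\sigma$ vanishes nowhere. Let $P\to X$ be the $(\PP^1)^d$-bundle parametrizing $d$-tuples of lines in $G$, and let $S_1,\dots,S_d$ be the tautological subbundles. Multiplication makes $S_1\otimes\dots\otimes S_d$ a line subbundle of $\Sym^dG$ on $P$. The rank $d$ bundle
$$\big(\Sym^dG/(S_1\otimes\dots\otimes S_d)\big)\otimes L^d$$
on $P$ is generated by $H^0(X,\Sym^dG\otimes L^d)$. Since $k$ has characteristic zero, the zero scheme $Y\subset P$ of the section induced by a general $\sigma$ is smooth of pure dimension $d$.

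The fibre of $Y$ over $x\in X$ consists of the ordered factorizations of the non-zero binary form $\sigma(x)$, so it is finite and non-empty. Hence any connected component of $Y$ is a cover. On it the subbundles $S_1\otimes\dots\otimes S_d$ and $L^{-d}$ of $\Sym^dG$ coincide.
\end{proof}

A \emph{pencil class} is a class $F=c_1(\phi^*\cO_{\PP^1}(1))$, where $\phi:X\to\PP^1$ is a surjective morphism. It satisfies $F^2=0$ and remains a pencil class on every cover.

\begin{corollary}\label{pencils}
Every ample class in $A^1(X)$ is, on some cover, a positive rational combination of pencil classes.
\end{corollary}

\begin{proof}
We can assume that the class is $c_1(L)$ with $L$ very ample. Apply Lemma \ref{binary} to $G=\cO_X^2$. Each $S_\nu^{-1}$ is the pull-back of $\cO_{\PP^1}(1)$ under a morphism to $\PP^1$, and the constant morphisms can be discarded.
\end{proof}

\section{Quotient bundles via divided differences}

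In this section $E$ is a vector bundle of rank $r\ge 2$ on $X$. For any bundle $Q$ we set
$$\ch'(Q)=\ch_0(Q)+\ch_1(Q)+\dots+\ch_{r-1}(Q).$$
The \emph{roots} of a full flag $E=E^0\supset E^1\supset\dots\supset E^r=0$ are the classes $x_i=c_1(E^{i-1}/E^i)$. We write $x=(x_1,\dots,x_r)$. For $1\le i<r$ the divided difference operator on polynomials in $t_1,\dots,t_r$ is
$$\partial_iP=\frac{P-s_iP}{t_i-t_{i+1}},$$
where $s_i$ exchanges $t_i$ and $t_{i+1}$.

\begin{lemma}\label{one-step}
Fix a full flag of $E$ with roots $x$, an index $1\le i<r$ and an ample class $h\in A^1(X)$. For all sufficiently large and divisible $n$ there exists a cover on which $E$ has $d$ full flags, with roots $x^{(1)},\dots,x^{(d)}$, such that for all $P\in A^*(X)[t_1,\dots,t_r]$ we have
$$\frac1d\sum_{\nu=1}^dP(x^{(\nu)})=\big((1+nh\,\partial_i)P\big)(x).$$
The condition on $n$ is preserved if $X$ is replaced by a cover.
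\end{lemma}

\begin{proof}
Set $G=E^{i-1}/E^{i+1}$. For large and divisible $n$ there is a line bundle $L$ with $c_1(L)=nh-x_{i+1}$ such that $G\otimes L$ is globally generated. This is the only condition on $n$. Let $S_1,\dots,S_d\subset G$ be given by Lemma \ref{binary}. The $\nu$-th flag is obtained by replacing $E^i$ with the preimage of $S_\nu$ in $E^{i-1}$. Then $x_i^{(\nu)}=x_i+x_{i+1}-c_1(S_\nu)$, so the average of the classes $x^{(\nu)}_i$ is $x_i+nh$.

Write $P=P_0+t_i\,\partial_iP$. Both $P_0$ and $\partial_iP$ are symmetric in $t_i$ and $t_{i+1}$. A polynomial with this symmetry takes the same value at $x^{(\nu)}$ as at $x$, because its value depends only on the Chern classes of $G$ and on the remaining roots. Averaging over $\nu$ gives the formula.
\end{proof}

Assume now that $E$ has a full flag with roots $x$. Let $U^1\subset A^1(X)$ be a finite-dimensional subspace containing $x_1,\dots,x_r$ and an ample class. Let $U^j\subset A^j(X)$ be the span of the products of $j$ elements of $U^1$, and set $U=\bigoplus_{j=0}^{r-1}U^j$. We say that $u\in U$ is \emph{attained} on a cover $Y$ if
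$$u=\sum_\alpha w_\alpha\ch'(Q_\alpha)\quad\text{in }A^*(Y)$$
for finitely many quotient bundles $Q_\alpha$ of $E_Y$ and positive rational numbers $w_\alpha$. Such a class is also attained on all covers of $Y$.

\begin{proposition}\label{attained}
Let $u=u_0+u_1+\dots+u_{r-1}\in U$. If $u_0>0$ and $u_1-u_0x_1$ is ample, then $u$ is attained on some cover.
\end{proposition}

\begin{proof}
Let $C\subset U_\RR=U\otimes\RR$ be the set of vectors $v$ with the following property: for every cover $Y$ and every neighbourhood of $v$, some class in this neighbourhood is attained on a cover of $Y$. Two vectors can be approximated one after the other along a tower of covers. So $C$ is a closed convex cone.

Every rational interior point $u$ of $C$ is attained. Indeed, choose a simplex with vertices in $C$ that contains $u$ in its interior. Along a tower of covers, replace the vertices by nearby attained classes. Then $u$ is a combination of these classes with positive rational coefficients.

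The conditions in the proposition define an open subset of $U_\RR$, so it suffices to show that this subset lies in $C$. For $1\le s<r$ set
$$P_s=\sum_{m=0}^{r-1}\frac{t_1^m+\dots+t_s^m}{m!}.$$
The value of $P_s$ at the roots of a flag is $\ch'$ of the rank $s$ quotient in this flag. We claim that for any indices $i_1,\dots,i_j$ and any ample classes $h_1,\dots,h_j\in U^1$ we have
\begin{equation}\label{limit}
h_1\cdots h_j\,\big(\partial_{i_1}\cdots\partial_{i_j}P_s\big)(x)\in C.
\end{equation}

Start from an arbitrary cover and apply Lemma \ref{one-step} to the given flag, with index $i_1$, class $h_1$ and an integer $n_1$. Next apply it successively to each of the $d$ new flags, with $i_2$, $h_2$ and one integer $n_2$ that is good for all of them, and continue in this way. We end with $d^j$ flags on a cover. The average of $P_s$ over these flags is
$$\big((1+n_1h_1\partial_{i_1})\cdots(1+n_jh_j\partial_{i_j})P_s\big)(x)\in U,$$
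so this class is attained. Each $n_\nu$ can be taken arbitrarily large. Dividing by $n_1\cdots n_j$ and letting all the $n_\nu$ tend to infinity, we get (\ref{limit}).

Let $\eta_e$ denote the complete homogeneous symmetric polynomial of degree $e$. We have $\partial_m\eta_e(t_1,\dots,t_m)=\eta_{e-1}(t_1,\dots,t_{m+1})$. Therefore
\begin{equation}\label{plus}
\partial_j\cdots\partial_2\partial_1\,(t_1^j)=1\qquad\text{for }1\le j\le r-1.
\end{equation}
For $j\ge 2$ we also have $\partial_2(t_1^j+t_2^j)=\eta_{j-1}(t_2,t_3)$ and $\partial_1\eta_{j-1}(t_2,t_3)=-\eta_{j-2}(t_1,t_2,t_3)$. Therefore
\begin{equation}\label{minus}
\partial_j\cdots\partial_3\,\partial_1\partial_2\,(t_1^j+t_2^j)=-1\qquad\text{for }2\le j\le r-1.
\end{equation}
A product of $j$ divided differences kills all polynomials of degree less than $j$. So for $2\le j\le r-1$, formula (\ref{limit}) for $s=1$ and $s=2$ shows that $C$ meets both cosets
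$$\pm h_1\cdots h_j+\bigoplus_{m>j}U^m.$$
Products of ample classes span $U^j$. By descending induction on $j$ it follows that $C$ contains the whole subspace $\bigoplus_{j\ge2}U^j_\RR$. Now (\ref{limit}) and (\ref{plus}) for $j=1$ show that $C$ contains all ample classes of $U^1$. Finally, $\ch'(E/E^1)\in C$, and hence $1+x_1\in C$. Adding these three kinds of vectors gives the required inclusion.
\end{proof}

In the next statement we no longer assume that $E$ has a flag. Its second condition will be responsible for stability.

\begin{corollary}\label{system}
Let $\kappa=\kappa_1+\dots+\kappa_{r-1}$, where $\kappa_j\in A^j(X)$ and $\kappa_1$ is ample. Then there exist a cover $Y$, finitely many quotient bundles $Q_\alpha$ of $E_Y$, and positive rational numbers $w_\alpha$ and $\lambda$ such that
\begin{enumerate}
\item $\sum_\alpha w_\alpha\ch'(Q_\alpha)=\lambda\ch'(E)+\kappa$,
\item for every field extension $K$ of $k(Y)$ and every $K$-subspace $0\ne M\subsetneq E_K$ we have
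$$\sum_\alpha w_\alpha\dim\im(M\to Q_{\alpha,K})>\lambda\dim M.$$
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{standard} we can assume that $E$ has a full flag and that $\kappa$ is a polynomial in divisor classes. We can also assume that $E$ has quotient line bundles $L_1,\dots,L_{r^2}$, any $r$ of which are linearly independent at the generic point. To construct these, apply Lemma \ref{standard} (2) repeatedly. At each step take for $Z$ the closure of the union of the linear spans, in the generic fibre of $\PP(E)$, of at most $r-1$ of the quotients already chosen.

Let $\epsilon>0$ be rational and set
$$\lambda=\frac{\epsilon(r^2+1)}{r},\qquad u=\lambda\ch'(E)+\kappa-\epsilon\sum_{\nu=1}^{r^2}\ch'(L_\nu).$$
Choose $U^1$ so large that $u\in U$. We have $u_0=\epsilon$, and $u_1$ tends to $\kappa_1$ as $\epsilon\to0$. So for small $\epsilon$ the class $u$ is attained, by Proposition \ref{attained}. To the quotients attaining $u$ we add the $L_\nu$, each with weight $\epsilon$. This gives the first condition.

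A non-zero subspace $M$ is killed by at most $r-1$ of the $L_\nu$. So the sum in the second condition is at least
$$\epsilon(r^2-r+1)>\epsilon\Big(r^2-r+1-\frac1r\Big)=\lambda(r-1)\ge\lambda\dim M.\qedhere$$
\end{proof}

\section{Stable bundles via elementary transformations}

\begin{theorem}\label{one-pencil}
Let $E$ be a vector bundle of rank $r\ge2$ on $X$ and let $F$ be a pencil class. Let $\kappa_j\in A^j(X)$, $j=1,\dots,r-1$, be classes with $\kappa_1$ ample. Then on some cover there exists a rank $r$ bundle $E'$ with $c_1(E')=c_1(E)$ and
$$\ch_i(E')=\ch_i(E)-F\kappa_{i-1}\qquad\text{for }i=2,\dots,r.$$
If $E$ is $H$-semistable for an ample line bundle $H$, then $E'$ can be chosen $H$-stable.
\end{theorem}

\begin{proof}
Let $\phi:X\to\PP^1$ define $F$. Replacing $X$ by a cover, we can assume that the quotients $Q_1,\dots,Q_m$ of Corollary \ref{system} exist on $X$.

We can also assume that $\lambda$ and all the $w_\alpha$ are integers. Indeed, let $n$ be a common denominator. Take a degree $n$ map $\PP^1\to\PP^1$ whose branch points are regular values of $\phi$. The fibre product $X\times_{\PP^1}\PP^1$ is smooth, and on any of its components we have $F=nF'$ for a pencil class $F'$. We replace $X$ by this component and $(F,\kappa,w_\alpha,\lambda)$ by $(F',n\kappa,nw_\alpha,n\lambda)$. This changes neither $F\kappa$ nor the two conditions of Corollary \ref{system}.

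\medskip

\emph{Construction.} Let $p>r$ be a prime, to be specified later. Choose pairwise disjoint sets $T_\alpha\subset\PP^1$ of regular values of $\phi$ with $|T_\alpha|=pw_\alpha$. Let $g:Y\to X$ be the cyclic covering of degree $p$ defined by the line bundle $\phi^*\cO(\sum w_\alpha)$ and the smooth divisor $\phi^{-1}(\bigcup T_\alpha)$. Then $Y$ is a smooth projective variety. The reduced preimages $D_\alpha\subset Y$ of the divisors $\phi^{-1}(T_\alpha)$ are pairwise disjoint, and $[D_\alpha]=w_\alpha F$ in $A^1(Y)$. Set
$$G=\ker\Big(g^*E\to\bigoplus_\alpha(g^*Q_\alpha)|_{D_\alpha}\Big),\qquad E'=G\otimes g^*\phi^*\cO(\lambda).$$
The displayed map is surjective and its target has projective dimension one. So $G$ is locally free of rank $r$. Since $F^2=0$, we have
$$\ch(G)=\ch(E)-F\sum_\alpha w_\alpha\ch(Q_\alpha),\qquad
\ch(E')=\ch(E)+F\Big(\lambda\ch(E)-\sum_\alpha w_\alpha\ch(Q_\alpha)\Big).$$
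By the first condition of Corollary \ref{system}, the last class equals $\ch(E)-F\kappa$ in degrees at most $r$. This proves the first assertion.

\medskip

\emph{Invariant subsheaves.} Now let $E$ be $H$-semistable. We compute degrees with respect to $H$ and divide degrees on $Y$ by $p$, so that $g^*$ preserves them. Set $e=F\cdot H^{d-1}>0$. Then $\mu(G)=\mu(E)-\lambda e$.

The Galois group of $g$ acts on $G$. We claim that for large $p$ there is no invariant saturated subsheaf $N\subset G$ of rank $0<s<r$ with $\mu(N)\ge\mu(G)$.

Assume that $N$ is such a subsheaf. By Galois descent its generic fibre comes from a saturated subsheaf $M\subset E$. As $g$ is flat, $g^*M$ is saturated in $g^*E$, and so $N=g^*M\cap G$. In particular, $\deg M\ge\deg N\ge s(\mu(E)-\lambda e)$.

Let $I_\alpha$ be the image of $M$ in $Q_\alpha$, let $\rho_\alpha$ be its rank and let $\bar I_\alpha$ be its saturation. Degrees of subsheaves of $E$ and of $Q_\alpha$ are bounded from above. Hence
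$$\deg\bar I_\alpha-\deg I_\alpha=\deg\bar I_\alpha+\deg\ker(M\to Q_\alpha)-\deg M\le b$$
for a constant $b$ that does not depend on $p$, on the sets $T_\alpha$, or on $N$. So the support of $\bar I_\alpha/I_\alpha$ contains at most $b$ prime divisors.

It follows that for all but at most $b$ points $t\in T_\alpha$, the map $M\to Q_\alpha$ has rank $\rho_\alpha$ at every generic point of $\phi^{-1}(t)$. For such $t$ the sheaf $g^*M/N$ has length $\rho_\alpha$ at every generic point of the reduced preimage of $\phi^{-1}(t)$, and this preimage has degree $e/p$. Since $w_\alpha$ and $\lambda$ are integers, the second condition of Corollary \ref{system} gives $\sum w_\alpha\rho_\alpha\ge\lambda s+1$. Using semistability of $E$ we get
$$\deg N\le\deg M-\frac ep\sum_\alpha\rho_\alpha(pw_\alpha-b)\le s\mu(E)-e(\lambda s+1)+\frac{ebrm}{p}.$$
For $p>brm$ the right hand side is less than $s\mu(G)$. This proves the claim.

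\medskip

\emph{Stability.} The maximal destabilizing subsheaf of $G$ is invariant, so the claim implies that $G$ is semistable. Suppose that $G$ is not stable. Then it contains a stable reflexive subsheaf $N$ of rank less than $r$ with $\mu(N)=\mu(G)$.

Let $\sigma$ generate the Galois group. Each conjugate of $N$ is isomorphic to the reflexive hull of one of the at most $r$ Jordan--H\"older factors of $G$. As $p>r$ is prime, it follows that $\sigma^*N\simeq N$. A choice of such an isomorphism makes $\sigma$ act linearly on $\Hom(N,G)$. An eigenvector is a non-zero, hence injective, map $N\to G$ with invariant image. The saturation of this image contradicts the claim. So $G$ and $E'$ are stable.
\end{proof}

\section{Bundles with prescribed Chern classes}

We will deduce Theorem \ref{main} from the following more precise result.

\begin{theorem}\label{precise}
Let $E$ be a vector bundle of rank $r\ge2$ on $X$. Let $\gamma_i\in A^i(X)$, $i=1,\dots,r$, be classes such that $\Delta(\gamma)-\Delta(E)$ is positive. Then on some cover there exists a rank $r$ bundle $E'$ with $c_i(E')=\gamma_i$ for $i=1,\dots,r$. If $E$ is $H$-semistable, then $E'$ can be chosen $H$-stable.
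\end{theorem}

\begin{proof}
We first pass to a cover on which $\Delta(\gamma)-\Delta(E)$ is a sum of products of two ample classes. By Lemma \ref{standard} (1), after a further cover we can twist $E$ by a line bundle so that $c_1(E)=\gamma_1$. This affects neither $\Delta(E)$ nor semistability.

Let $\chi_1,\dots,\chi_r$ be the components of the Chern character attached to $\gamma_1,\dots,\gamma_r$ by Newton's formulas. A bundle has Chern classes $\gamma_1,\dots,\gamma_r$ if and only if it has $\ch_i=\chi_i$ for $i\le r$. Set $\delta_i=\ch_i(E)-\chi_i$. Then $\delta_1=0$ and
$$\delta_2=\frac{\Delta(\gamma)-\Delta(E)}{2r}=a_1b_1+\dots+a_qb_q,$$
where $q\ge1$ and the classes $a_\nu$, $b_\nu$ are ample.

By Lemma \ref{standard} (3) we can assume that $\delta_3,\dots,\delta_r$ lie in the ideal generated by finitely many ample classes. By Corollary \ref{pencils} we can then assume that there are pencil classes $F_1,\dots,F_l$ such that
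$$\delta_i=\sum_{j=1}^lF_j\,\kappa^{(j)}_{i-1}\qquad\text{for }3\le i\le r$$
with some $\kappa^{(j)}_{i-1}\in A^{i-1}(X)$. For a small rational $\epsilon>0$ the class $a_1'=a_1-\epsilon(F_1+\dots+F_l)$ is ample. Setting $\kappa_1^{(j)}=\epsilon b_1$ we get
$$\delta_2=\sum_{j=1}^lF_j\,\kappa_1^{(j)}+a_1'b_1+a_2b_2+\dots+a_qb_q.$$
Now apply Corollary \ref{pencils} to $a_1',a_2,\dots,a_q$. On a cover, the last $q$ terms become a sum $\sum_{j=l+1}^nF_j\,\kappa_1^{(j)}$ with pencil classes $F_j$ and ample classes $\kappa_1^{(j)}$. For $j>l$ and $i\ge 2$ put $\kappa^{(j)}_i=0$. Altogether we have
$$\delta_i=\sum_{j=1}^nF_j\,\kappa^{(j)}_{i-1}\qquad\text{for }2\le i\le r,$$
and every $\kappa_1^{(j)}$ is ample.

It remains to apply Theorem \ref{one-pencil} successively to $(F_1,\kappa^{(1)}),\dots,(F_n,\kappa^{(n)})$. The last bundle has $\ch_i=\chi_i$ for all $i\le r$. If $E$ is semistable, then each step can be made to produce a stable bundle.
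\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The second part is Theorem \ref{precise} for $E=\cO_X^r$.

For the first part, let $H$ be an ample line bundle and $h=c_1(H)$. If $a$ and $b$ are ample classes, then
$$c^2h^2-ab=a(ch-b)+(ch-a)\,ch$$
is a sum of products of ample classes for large $c$. By Lemma \ref{standard} (3), on some cover $\Delta(\gamma)$ is a sum of terms $\pm ab$ with $a$ and $b$ ample. So $\Delta(\gamma)+nh^2$ is positive for all large $n$. Therefore Theorem \ref{precise} applies for large $m$ to the bundle
$$E=H^m\oplus H^{-m}\oplus\cO_X^{r-2},$$
which has $\Delta(E)=-2rm^2h^2$. On a further cover the resulting bundle has a full flag, and we replace it by the associated graded bundle.
\end{proof}

\begin{corollary}\label{projective-space}
Let $n,r\ge2$, let $h$ be the hyperplane class on $\PP^n$ and let $c_1,\dots,c_r\in\QQ$. The classes $c_ih^i$ are the Chern classes of an $h$-semistable bundle of rank $r$ on some cover of $\PP^n$ if and only if one of the following conditions holds:
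\begin{enumerate}
\item $2rc_2>(r-1)c_1^2$,
\item $c_i=\binom ri(c_1/r)^i$ for all $i\le\min(r,n)$.
\end{enumerate}
In the first case the bundle can be chosen stable.
\end{corollary}

\begin{proof}
In the first case we apply Theorem \ref{main}. In the second case we take $L^{\oplus r}$ with $c_1(L)=c_1h/r$.

Conversely, let $E$ be a semistable bundle with the given Chern classes. Bogomolov's inequality gives $2rc_2\ge(r-1)c_1^2$. If equality holds, then on a further cover $E\otimes L^{-1}$ is semistable with $c_1=c_2=0$. Such a bundle is numerically flat and all its Chern classes are numerically trivial (see \cite[Theorem 2]{Si1} and \cite[Corollary 1.19]{DPS}). This is the second condition.
\end{proof}

\begin{example}
Let $h$ be an ample class on $X$ and let $\epsilon>0$ be rational. By Theorem \ref{main} there are stable bundles on covers of $X$ with $c_1=0$, $c_2=\epsilon h^2$, and with $c_3,\dots,c_r$ prescribed at will. For example, $c_3$ can be any homologically trivial class that is non-zero modulo algebraic equivalence. For $\epsilon=0$ such a bundle would be numerically flat, and the weak form of Bloch's conjecture \cite{La2} predicts that all its Chern classes are torsion modulo algebraic equivalence. So this conjecture has no approximate version that is uniform over finite covers.
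\end{example}

\section{Algebraization of topological bundles}

In this section $k=\CC$. We use the following special case of Bhatt's theorem \cite[Theorem 1.1]{Bh}, combined with the comparison of \'etale and singular cohomology. If $Y$ is a projective variety, $B$ is a finite abelian group and $j>0$, then every class in $H^j(Y,B)$ vanishes after pull-back along some finite surjective morphism. The source of this morphism can be taken to be a normal variety.

\begin{lemma}\label{torsion}
Let $V$ and $W$ be topological complex vector bundles of rank $r$ on a projective variety $Y$, with the same rational Chern classes. Then there is a finite surjective morphism $f:Y'\to Y$ from a normal variety such that $f^*V\simeq f^*W$.
\end{lemma}

\begin{proof}
The differences of the integral Chern classes are torsion, so they are Bocksteins of classes with finite coefficients. After a finite pull-back we can assume that they vanish. Then the classifying maps of $V$ and $W$ become homotopic after composing with
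$$c=(c_1,\dots,c_r):BU(r)\to P_0:=\prod_{i=1}^rK(\ZZ,2i).$$

The map $c$ is a rational equivalence of simply connected spaces of finite type. So its Moore--Postnikov tower consists of principal fibrations $P_j\to P_{j-1}$, $j\ge1$, with fibres $K(B_j,j)$ for finite abelian groups $B_j$. If two maps $Y\to P_j$ become homotopic in $P_{j-1}$, then they differ by the action of a class in $H^j(Y,B_j)$. This class is killed by a further finite pull-back. Finite pull-backs do not change the dimension, so after finitely many steps the two maps are homotopic in $P_j$ for some $j>2\dim Y$. Then they are homotopic in $BU(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{topological}]
Assume the first condition and lift the classes $c_i(V)$ to $\gamma_i\in A^i(X)$. By Theorem \ref{main}, on some cover there is an algebraic bundle of rank $r$ with the same rational Chern classes as $V$. Now we apply Lemma \ref{torsion}.

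Conversely, let $g:\tilde Y\to X$ be the composition of $f$ with a resolution of singularities of $Y$. Then the classes $\deg g\cdot c_i(V)=g_*c_i(g^*V)$ are algebraic.
\end{proof}

\section{Rigidity theorem for flat bundles}

We continue to work over $\CC$. The following result is \cite[Theorem 1]{CS}. The projective case, which is all we need, goes back to Simpson.

\begin{theorem}\label{corlette-simpson}
Let $Y$ be a smooth projective variety and let $\rho:\pi_1(Y)\to\SL(2,\CC)$ be a Zariski dense representation. If the projectivization of $\rho$ does not factor through a morphism from $Y$ to an orbicurve, then $\rho$ is an isolated point of the $\SL(2,\CC)$-character variety of $Y$.
\end{theorem}

The examples below are quaternionic Shimura varieties. Shimura varieties of this kind also appear in Langer's study \cite{La2} of Bloch's conjecture in rank $2$.

\begin{theorem}\label{rigid}
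For every $d\ge2$ there exist a smooth projective variety $X$ of dimension $d$ and a unitary flat bundle $E$ of rank $2$ on $X$ with the following property. If $f:Y\to X$ is any surjective morphism from a projective variety, then $f^*E$ and the trivial bundle are not members of
\begin{enumerate}
\item a family of flat bundles with connected base, or
\item a family of numerically flat bundles with connected base, or
\item a family of vector bundles with irreducible base.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a totally real number field of degree $d+1$ and a quaternion algebra over it that is ramified at exactly one infinite place. Let $\Gamma$ be a torsion-free arithmetic subgroup of the group of elements of norm one. Then $X=\Gamma\backslash\HH^d$, where $\HH$ is the upper half-plane, is a smooth projective variety with fundamental group $\Gamma$. The ramified infinite place gives an injective homomorphism $\rho:\Gamma\to SU(2)$. Let $E$ be the associated flat bundle.

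Families pull back to a resolution of singularities, so we can assume that $Y$ is smooth. Let $\rho_Y$ be the pull-back of $\rho$. The image of $\pi_1(Y)$ has finite index in $\Gamma$, so it is not virtually solvable. Hence $\rho_Y$ is Zariski dense in $\SL(2,\CC)$.

Suppose that the projectivization of $\rho_Y$ factors through a morphism to an orbicurve. Let $Z$ be a connected component of a general fibre. As $-1\notin\Gamma$, the projectivization of $\rho$ is injective, so $\pi_1(Z)\to\Gamma$ is trivial. Then $f|_Z$ lifts to a holomorphic map $Z\to\HH^d$, which must be constant. This gives $\dim f(Y)\le1$, a contradiction. So $\rho_Y$ is isolated, by Theorem \ref{corlette-simpson}.

Let $M$ be the $\GL(2,\CC)$-character variety of $Y$. Let $T\subset M$ be the set of classes $\rho_Y\otimes\chi$, where $\chi\in\Hom(\pi_1(Y),\CC^*)$. Squaring is a finite \'etale endomorphism of this group of characters. Since $\det(\rho_Y\otimes\chi)=\chi^2$, the map $\chi\mapsto\rho_Y\otimes\chi$ is finite, and so $T$ is closed. If $\rho'$ is close to $\rho_Y\otimes\chi$, then $\det\rho'=\chi'^2$ for some $\chi'$ close to $\chi$. Then $\rho'\otimes\chi'^{-1}$ has trivial determinant and is close to $\rho_Y$, so it is conjugate to $\rho_Y$. Thus $T$ is also open. It consists of irreducible representations, so it does not contain the trivial one.

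A family of flat bundles induces a continuous map from its base to $M$, which proves the first assertion. A family of numerically flat bundles, taken with zero Higgs field, induces a morphism to the moduli space of semistable Higgs bundles with vanishing rational Chern classes. By \cite[Theorem 7.18]{Si2} this space is homeomorphic to $M$, with $f^*E$ corresponding to $\rho_Y$ and $\cO_Y^2$ to the trivial representation. This proves the second assertion.

In the third case we restrict the family to the open set on which its members are semistable. This set is irreducible and contains the two given points. Its members have vanishing rational Chern classes, so they are numerically flat. Hence the third assertion follows from the second one.
\end{proof}

\begin{remark}
For $d=2$ the Chern classes of $E$ are algebraically equivalent to zero, so the obstruction in Theorem \ref{rigid} is independent of Bloch's conjecture. The theorem does not exclude chains of deformations that pass through unstable bundles. We do not know whether, in arbitrary rank and dimension, two bundles with the same Chern classes modulo algebraic equivalence can always be joined by such a chain on a finite cover.
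\end{remark}

\end{document}
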